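# Dynamic Forest Completion and Constant Worst-Case Recourse for Fully Dynamic Steiner Trees

Claude

*Autonomous unpublished manuscript*

## Abstract

Maintaining a light tree on a changing set of points is a basic task in network design, where the aim is to change few edges per update. A constant number of changes is known to give a constant-factor approximation when the count is amortized, or when all updates are of one kind. Gupta and Kumar (2014) left open whether this is possible in the worst case when insertions and deletions are mixed. We prove that it is, with the optimal approximation factor. Our deterministic algorithm changes $O(\varepsilon^{-4}\log^2(1/\varepsilon))$ edges per update and maintains a $(2+\varepsilon)$-approximate Steiner tree in any metric space. The tree spans exactly the current points and has bounded degree. The algorithm adapts the metric forest completion method of Veldt et al. It connects components through representatives and charges the resulting detours to the components' own edges.

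## 1 Introduction

Connecting points in a metric space by a light tree is a classical optimization problem. In applications such as multicast routing, the point set changes as users join and leave, and every rerouted link causes disruption. Imase and Waxman [5] formalized this in 1991 as the dynamic Steiner tree problem. After each insertion or deletion, an algorithm must restore a tree of nearly minimum weight while changing few edges. The number of changed edges is called the *recourse*.

A constant approximation with constant worst-case recourse is known for insertions alone [3] and for deletions alone [4]. When both are allowed, the known constant bound on recourse is amortized [4]. To our knowledge the worst-case question has remained open, and there are two obstacles. First, deleting a point of high degree breaks the tree into many pieces at once. Second, deleting a few distant points can shrink the optimum enormously, which exposes parts of the tree that were previously too light to matter. An algorithm must therefore keep every distance scale in good condition, with a budget that does not depend on the number of scales.

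**The present work: dynamic forest completion.** Our starting point is the metric forest completion method of Veldt et al. [8], which was designed to save distance queries. Given an initial forest, it considers only new edges that touch a *representative* of some component. The detours through representatives are paid for by the weight of the forest, and an orientation of a tree ensures that nothing is charged too often.

We use this idea to control degrees. The representatives are the points that still have room for another edge. Every other node reaches a representative through an initial forest inside the current tree. These nodes have many incident edges or heavily penalized ones, so the charge is only a small fraction of the tree's weight. We combine this with a new argument showing that it suffices always to repair the heaviest improvable edge. Our contributions are as follows.

- **Constant worst-case recourse.** We maintain a spanning tree of the current points with $O(\varepsilon^{-4}\log^2(1/\varepsilon))$ changes per insertion or deletion (Theorem 4.5).
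- **Optimal approximation factor.** The tree is within $1+\varepsilon$ of the shortest Hamiltonian path, and hence within $2+\varepsilon$ of both the optimal Steiner tree and the minimum spanning tree. Beating the factor 2 with the points seen so far requires linear recourse (Theorem 3.1).
- **Dynamic tours.** The same recourse suffices for a $(2+\varepsilon)$-approximate traveling salesman tour.
- **A small budget for insertions.** Without deletions, $q$ swaps per update give the factor $2^{1+1/q}$. In particular, one swap gives the factor 4 (Theorem 4.6).

## 2 Technical Preliminaries

### 2.1 Trees, paths and tours

Let $d$ be a metric. The *length* $d(H)$ of an edge set $H$ is the sum of the distances between the endpoints of its edges. For a finite set $S$, we write $\mathrm{HP}(S)$, $\mathrm{TSP}(S)$ and $\mathrm{MST}(S)$ for the minimum length of a Hamiltonian path, a tour and a spanning tree. We write $\mathrm{St}(S)$ for the minimum length of a Steiner tree, which may use any points of the space. Doubling a tree and shortcutting gives
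$$\mathrm{HP}(S)\le \mathrm{TSP}(S)\le 2\,\mathrm{St}(S)\le 2\,\mathrm{MST}(S).$$

### 2.2 Counting edges by scale

Let $H$ be an edge set with weights $w\ge 0$. For paths we always take $w=d$. Let $N_H(x)$ be the number of edges of weight greater than $x$, and write $\ln^+u=\max\{0,\ln u\}$. For $\theta>0$ define
$$\Phi_\theta(H)=\sum_{e\in H}\ln^+\frac{w(e)}{\theta}=\int_\theta^\infty N_H(x)\frac{dx}{x},\qquad 
\Omega_\theta(H)=\sum_{e\in H}\min\Big\{1,\frac{w(e)^2}{\theta^2}\Big\}.$$
Integrating one edge at a time gives
$$\int_0^\infty\Phi_\theta(H)\,d\theta=w(H),\qquad \int_0^\infty\Omega_\theta(H)\,d\theta=2w(H).\tag{1}$$
We also need the partial integral
$$g_L(y)=\int_0^L\ln^+\frac y\theta\,d\theta=\begin{cases}y&\text{if }y\le L,\\ L(1+\ln(y/L))&\text{if }y>L.\end{cases}$$
This function is increasing and concave, with derivative $\min\{1,L/y\}$.

## 3 Dynamic Forest Completion

### 3.1 Formalizing the problem

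The set $S$ is initially empty. Each update either deletes a point or inserts one, and an inserted point reveals its distances to all earlier points. Each insertion creates a new node, so two nodes may be at distance zero. After each update the algorithm outputs a tree connecting $S$. The recourse of the update is the number of edges added or removed.

The model of [4, 5] lets the output use deleted points. Our trees do not use them, so our upper bound holds with or without this permission. The following known example (see [7]) identifies the factor we should aim for.

**Theorem 3.1.** *Suppose an algorithm uses only points that have already arrived and always outputs a tree of length at most $(2-\varepsilon)\mathrm{MST}(S)$. Then on some sequence of $n+1$ insertions it adds at least $\varepsilon n$ edges in one update.*

*Proof.* Insert $n$ points at pairwise distance 2, followed by a point at distance 1 from all of them. Now $\mathrm{MST}(S)=n$. If the last update adds $k$ edges, the tree has length at least $2n-k$. ∎

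### 3.2 The working tree

Fix $0<\varepsilon\le 1/5$ and set
$$M=\lceil 10^6\varepsilon^{-3}\ln(1/\varepsilon)\rceil,\qquad K=\lceil 10\,\varepsilon^{-1}M\ln M\rceil .$$
The analysis also uses
$$\lambda=\ln(2M^2),\qquad \kappa=\frac{1300}{\varepsilon^2M},\qquad \eta=\frac2M+5\kappa\lambda .$$
Since $\lambda\le 25\ln(1/\varepsilon)$, we have $\eta\le\varepsilon/4$.

The algorithm keeps an internal *working tree* $T$ on a node set $V\supseteq S$. Nodes in $S$ are *live*, and the others are deleted points, which we call *dead*. Every edge is labeled *firm* or *soft*, and its *weight* is
$$w(e)=\begin{cases}d(e)&\text{if $e$ is firm},\\ M\,d(e)&\text{if $e$ is soft}.\end{cases}$$
We maintain two invariants.

1. Firm edges join live nodes, and each node has at most $M$ of them.
2. Every dead node has degree at least 3.

A live node is *full* if it has $M$ firm edges and *open* otherwise. Full nodes and dead nodes are *closed*. Soft edges are available between any two nodes, so they allow immediate repairs. Their penalty makes the algorithm replace them with firm edges when it can.

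A *swap* replaces an edge $e$ with $w(e)>0$ by a labeled edge $f$ so that

- $T-e+f$ is a tree,
- $w(f)\le w(e)/(1+\varepsilon)$, and
- if $f$ is firm, both of its endpoints are open before the swap.

The edge $f$ may join the same pair of nodes as $e$. The *level* of the swap is $w(e)$. Let $\operatorname{top}(T)$ be the largest level of an available swap, or 0 if there is none.

### 3.3 The initial forest and its representatives

The following forest is used only in the analysis. Root a nonempty working tree at a leaf, or at its only node. All leaves are open. A dead node has at least two children, and a full node has at least $M-1$ children joined to it by firm edges.

We define a representative $s(v)$ and a height $h(v)$ from the bottom up. For a node $c$ with parent $v$, write $\rho(c)=d(v,c)+h(c)$.

- If $v$ is open, set $s(v)=v$ and $h(v)=0$.
- If $v$ is closed, choose a child $c$ minimizing $\rho(c)$ and call it the *first child* of $v$. Set $s(v)=s(c)$ and $h(v)=\rho(c)$.

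The edges to first children form the *initial forest* $F$. Each component of $F$ is a downward path that ends at its only open node, which is its representative. The path from $v$ to $s(v)$ has length $h(v)$. Swaps may add a firm edge between any two representatives, so the algorithm in effect searches for a good completion of $F$.

## 4 Dynamic Completion Algorithm

Algorithm 1 gives the procedure for one update. To *prune* means to repeatedly remove a dead node of degree at most 2. If the node has degree exactly 2, its two neighbors are joined by a soft edge.

> **Algorithm 1** (Dynamic-Complete)
>
> 1. If $v$ is inserted, add it to $V$ and join it to a nearest other node of $V$, if there is one, by a soft edge.
> 2. If $v$ is deleted, relabel its firm edges as soft, declare it dead, and prune.
> 3. Repeat $K$ times, stopping early if $\operatorname{top}(T)=0$: perform a swap of level $\operatorname{top}(T)$, and prune.
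> 4. Output the tree on $S$ described in Theorem 4.5.

A *step* is one execution of line 1, of line 2, or of the body of line 3. Every step preserves both invariants.

Removing a node of degree 2 changes no other degree. A swap can lower the degrees of only two nodes, each by one. A deleted leaf lowers the degree of only one node. Hence each step removes at most two nodes and at most five edges.

### 4.1 Charging detours to the tree

We first show that few nodes are far from their representatives, provided no heavy edge can be swapped. Nothing is assumed about the light edges.

**Lemma 4.1.** *Let $x>0$ and $y=\varepsilon x/4$. If $\operatorname{top}(T)\le x$, then at most $400\,\Omega_x(T)/(\varepsilon^2M)$ nodes satisfy $h(v)>y$.*

*Proof.* Let $c$ be a child of a closed node $v$ other than its first child. The tree path between $s(v)$ and $s(c)$ has length $h(v)+\rho(c)\le2\rho(c)$, and a firm edge between these two nodes is allowed. Therefore
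$$w(e)\le\max\{x,\,4\rho(c)\}\quad\text{for every edge $e$ on this path},\tag{2}$$
since otherwise $e$ could be swapped at a level above $x$.

For $t>0$, let $B(t)$ count the nodes with $h(v)>t$. These nodes are closed, and each of their children $c$ has $\rho(c)>t$. We divide them into four classes.

*(a) Full nodes.* Each firm child edge either has weight above $t/2$ or leads to a child of height above $t/2$. So the size of this class satisfies
$$B_a(t)\le\frac{N_T(t/2)+B(t/2)}{M-1}.$$

*(b) Dead nodes whose child edges all have length at most $t/10$.* Each has two children of height above $0.9t$, so there are at most $B(0.9t)/2$ of them.

*(c) Dead nodes whose longest child edge has length above $t/10$ and weight at most $x$.* There are at most $N_T(Mt/10)$ of these, and none unless $t<10x/M$.

*(d) Dead nodes $v$ whose longest child edge $e$ has length above $t/10$ and weight above $x$.* Choose a child $c$, other than the first, such that $e$ lies on the path between $s(v)$ and $s(c)$. By (2),
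$$4\rho(c)\ge w(e)>\max\{x,\,Mt/10\}.$$
Thus $\rho(c)>2t$. By (2) again, every soft edge on the path from $v$ down to $s(c)$ has length at most $4\rho(c)/M$.

Let $Z$ be the set of nodes on the path from $c$ to $s(c)$ whose height exceeds $\rho(c)/2$. It is an initial segment of that path, and all its nodes have height above $t$. Suppose $Z$ contains no full node. Then the first $|Z|+1$ edges on the path from $v$ to $s(c)$ each have a dead endpoint, so they are soft. Their total length is at least $\rho(c)/2$, which gives $|Z|\ge M/8-1\ge M/16$.

The node $c$ is the top of its component of $F$, so different nodes $v$ give disjoint sets $Z$. Class (d) therefore has at most $B_a(t)+16B(t)/M$ members.

Adding the four bounds gives
$$B(t)\le \frac{2\big(N_T(t/2)+B(t/2)\big)}{M-1}+\frac{B(0.9t)}2+\frac{16B(t)}M+N_T\Big(\frac{Mt}{10}\Big)\mathbf 1\Big[t<\frac{10x}M\Big].$$
Multiply by $2t/y^2$ and integrate over $0<t<y$. The left side becomes
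$$\mu=\sum_v\min\{1,\,h(v)^2/y^2\}\ \ge\ B(y).$$
For $0<\alpha\le1$, the term $B(\alpha t)$ contributes at most $\mu/\alpha^2$. The term $N_T(t/2)$ contributes $\Omega_{y/2}(T)\le64\,\Omega_x(T)/\varepsilon^2$. The last term contributes at most $(10x/(My))^2\,\Omega_x(T)$. Since $M\ge1000$,
$$\mu\le\Big(\frac8{M-1}+\frac1{1.62}+\frac{16}M\Big)\mu+\Big(\frac{128}{M-1}+\frac{1600}{M^2}\Big)\frac{\Omega_x(T)}{\varepsilon^2}\le\frac23\mu+\frac{130\,\Omega_x(T)}{\varepsilon^2M}.$$
Rearranging proves the lemma. ∎

Rerouting a Hamiltonian path through the representatives now bounds the number of heavy edges.

**Lemma 4.2.** *If $T$ is nonempty, $x>0$ and $\operatorname{top}(T)\le x$, then every Hamiltonian path $P$ on $S$ satisfies*
$$N_T(x)\le N_P\Big(\frac{x}{1+2\varepsilon}\Big)+\kappa\,\Omega_x(T).$$

*Proof.* Keep the notation $y$ and $B$ from the previous proof. Deleting the edges of weight above $x$ splits $T$ into $N_T(x)+1$ pieces.

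Consider a piece with no open node, and let $v$ be a deepest node in it. All child edges of $v$ have weight above $x$. If $v$ is full, it has at least $M-1$ such edges. If $v$ is dead, take a child $c$ other than the first. By (2),
$$h(c)=\rho(c)-d(v,c)\ge\Big(\frac14-\frac1M\Big)w(v,c)>y.$$
Hence at most $N_T(x)/(M-1)+B(y)$ pieces have no open node.

Next replace each node $u$ of $P$ by $s(u)$. The resulting sequence visits every piece that has an open node. Suppose $uu'$ is an edge of $P$ and $s(u)$, $s(u')$ lie in different pieces. No swap has level above $x$, so $d(s(u),s(u'))>x/(1+\varepsilon)$. Thus either $u$ or $u'$ has height above $y$, or
$$d(u,u')>\frac x{1+\varepsilon}-2y\ge\frac x{1+2\varepsilon}.$$
So at most $1+N_P(x/(1+2\varepsilon))+2B(y)$ pieces have an open node.

Add the two counts, apply Lemma 4.1, and use $N_T(x)\le\Omega_x(T)$. ∎

### 4.2 Heavy edges during a sequence of updates

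Lemma 4.2 applies at a scale only when there is no work left above that scale. We must also control the periods during which the algorithm is occupied with heavier edges.

Let $T_i$ be the working tree after step $i$, with $T_0$ empty. For a node $v$, let $a_v$ be its distance to the nearest other node of $V$ when it is inserted. Let $r_v$ be the corresponding distance when it is removed by pruning. Define
$$\psi(u)=\ln^+u+2\min\{1,u\}.$$

**Lemma 4.3.** *Let $\theta>0$. Suppose $T_\tau,\dots,T_z$ are nonempty and $\operatorname{top}(T_\tau)\le\theta$. Let $A$ and $R$ be the sets of nodes inserted and removed in steps $\tau+1,\dots,z$. Then every Hamiltonian path $Q$ on the nodes of $T_z$ satisfies*
$$\Phi_{2M^2\theta}(T_\tau)+\sum_{v\in A}\ln^+\frac{a_v}{M\theta}\ \le\ \Phi_{M\theta}(Q)+\sum_{v\in R}\psi\Big(\frac{r_v}{M\theta}\Big)+4|A|.$$

*Proof.* Start with $Q$. For each $v\in R$, add a *pointer* of length $r_v$ from $v$ to its nearest node at the time of its removal. This gives a tree $H$ on all nodes present during the period. Each node is present for an interval of time, and the two endpoints of any edge of $H$ are present at a common moment.

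Fix $x\ge M\theta$. We form disjoint *groups* of two kinds:

- the $N_{T_\tau}(2Mx)+1$ pieces of $T_\tau$ left after deleting its edges of weight above $2Mx$;
- the singletons $\{v\}$ with $v\in A$ and $a_v>x$.

We claim that every walk in $H$ between two different groups has length above $x$. If both groups are pieces, their distance exceeds $x$, since otherwise a soft edge between them would give a swap of level above $2Mx>\theta$. In the remaining case, the walk ends at a singleton $\{v\}$ and starts at a node that was inserted before $v$. The time intervals of consecutive nodes on the walk intersect. So some node on the walk was present immediately before $v$ was inserted, and that node is at distance at least $a_v>x$ from $v$. This proves the claim.

Delete the edges of $H$ longer than $x$. This leaves
$$1+N_Q(x)+|\{v\in R:r_v>x\}|$$
components. Consider a component that meets $j\ge2$ groups, and take a closed walk traversing each of its edges twice. The walk contains $j$ nonoverlapping stretches that each join two different groups and have no group node in their interior. Each stretch is longer than $x$, and none uses an edge with both endpoints in one group. Let $W$ be the total length of the component's edges that do not lie within one group. Then $jx\le2W$. Thus every component meets at most $1+2W/x$ groups.

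Let $E'$ consist of the pointers and the at most $2|A|$ edges of $Q$ that touch $A$. Any other edge of $H$ joins two nodes of $T_\tau$, so it lies within one group if its length is at most $x$. Summing over components gives
$$N_{T_\tau}(2Mx)+|\{v\in A:a_v>x\}|\le N_Q(x)+|\{v\in R:r_v>x\}|+\frac2x\sum_{e\in E',\ d(e)\le x}d(e).$$
Integrate against $dx/x$ over $x\ge M\theta$. In the last term, each $e\in E'$ contributes $2\min\{1,d(e)/(M\theta)\}$. The stated inequality follows. ∎

Our main guarantees use two further observations. The first says that pruning a node almost pays for its $\psi$ term.

**Observation 1.** *Suppose that removing a single node $v$ during pruning turns $T'$ into a nonempty tree $T''$. Then for every $L>0$,*
$$\int_0^L\Big[\Phi_\theta(T'')-\Phi_\theta(T')+\psi\Big(\frac{r_v}{M\theta}\Big)\Big]d\theta\le\frac LM .$$

*Proof.* The edges at $v$ are soft and have weight at least $p=Mr_v$. If $v$ is a leaf, then $\sum_e g_L(w(e))$ drops by at least $g_L(p)$. If $v$ has two edges of weights $w_1$ and $w_2$, the triangle inequality and concavity show that the drop is at least
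$$g_L(w_1)+g_L(w_2)-g_L(w_1+w_2)\ge2g_L(p)-g_L(2p).$$
In both cases the drop is at least $L\ln^+(p/L)$.

We may assume $p>0$. Put $u=p/M^2$ and $J=\int_0^L\psi(u/\theta)\,d\theta$.

If $u\ge L$, then $J=L(3+\ln(u/L))\le L\ln(p/L)$. If $u<L$, then $J=u(3+2\ln(L/u))$, which increases with $u$ and is at most $3L$. The drop covers this when $p\ge e^3L$. Otherwise $u<e^3L/M^2$, and
$$J\le \frac{21L(3+4\ln M)}{M^2}\le \frac LM. \qquad ∎$$

The second observation is the standard stability of Euler tours, which was used for online tours in [7].

**Observation 2.** *Suppose a forest with some marked nodes changes by adding or removing an edge or an isolated node, by unmarking a node, or by replacing an unmarked node of degree 2 with an edge. Then we can maintain, for each of its trees, a cycle through the marked nodes of at most twice the tree's length. Each change to the forest alters $O(1)$ cycle edges.*

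*Proof.* For each tree, keep a closed walk that traverses every edge twice, and designate one visit to each marked node. The cycle joins consecutive designated visits, so its length is bounded by the triangle inequality. Adding an edge splices two walks together, and removing an edge splits one walk into two. A designated visit stays in place through either operation, so each cycle is cut and rejoined in at most two places. Unmarking a node shortcuts one visit. Replacing an unmarked node leaves the cycle unchanged. ∎

### 4.3 Main approximation guarantees

**Theorem 4.4.** *After Algorithm 1 processes any update, $w(T)\le(1+3\varepsilon)\,\mathrm{HP}(S)$.*

*Proof.* Assume $S\neq\emptyset$, and let $T=T_z$ be the current working tree. Let $P$ be a shortest Hamiltonian path on $S$. Let $Q$ be a Hamiltonian path on $V$ obtained by doubling and shortcutting $T$, so that $d(Q)\le2w(T)$. Define
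$$\Lambda_i=\min_{i\le j\le z}\operatorname{top}(T_j).$$
This sequence is nondecreasing, and $\Lambda_z\le w(T)$.

*A bound at one scale.* Fix $\theta>0$, and let $\tau\le z$ be the last index with $\operatorname{top}(T_\tau)\le\theta$. Then $i>\tau$ holds exactly when $\theta<\Lambda_i$. Every $T_i$ with $i>\tau$ has an edge, and one step cannot turn the empty tree into a tree with an edge. So $T_\tau,\dots,T_z$ are nonempty.

Let $m$ be the number of updates among the steps after $\tau$. Undo these updates on $P$, skipping inserted points and appending deleted ones. This gives a Hamiltonian path on the live nodes of $T_\tau$ with at most $m$ edges outside $P$. Each step removes at most five edges, and relabeling in line 2 only increases weights. Hence for $x\ge\theta$,
$$\Omega_x(T_\tau)\le\Omega_\theta(T_\tau)\le\Omega_\theta(T)+5(z-\tau).$$
Apply Lemma 4.2 to $T_\tau$ and integrate against $dx/x$ over $\theta\le x\le2M^2\theta$. We obtain
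$$\Phi_\theta(T_\tau)-\Phi_{2M^2\theta}(T_\tau)\le\Phi_{\theta/(1+2\varepsilon)}(P)+\lambda m+\kappa\lambda\big(\Omega_\theta(T)+5(z-\tau)\big).\tag{3}$$

For a step $i$ with $\Lambda_i>0$, define
$$\Delta_i(\theta)=\Phi_\theta(T_i)-\Phi_\theta(T_{i-1})+\sum_{v\text{ removed in step }i}\psi\Big(\frac{r_v}{M\theta}\Big)+5\kappa\lambda+\chi_i(\theta),$$
where
$$\chi_i(\theta)=\begin{cases}0&\text{for a swap},\\ \lambda+4&\text{for a deletion},\\ \lambda+4-\ln^+\dfrac{a_v}{M\theta}&\text{for the insertion of }v.\end{cases}$$
Add (3) to Lemma 4.3, and telescope $\Phi_\theta$ from $T_\tau$ to $T$. The result is
$$\Phi_\theta(T)\le\Phi_{\theta/(1+2\varepsilon)}(P)+\kappa\lambda\,\Omega_\theta(T)+\Phi_{M\theta}(Q)+\sum_{i:\ \theta<\Lambda_i}\Delta_i(\theta).$$

*Adding up the scales.* Integrate over all $\theta>0$ and use (1). Since $2\kappa\lambda+2/M\le\eta$,
$$w(T)\le(1+2\varepsilon)\,d(P)+\eta\,w(T)+\sum_{i=1}^z I_i,\qquad\text{where } I_i=\int_0^{\Lambda_i}\Delta_i(\theta)\,d\theta\tag{4}$$
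and $I_i=0$ when $\Lambda_i=0$.

*The contribution of one step.* By Observation 1, the pruning in step $i$, its $\psi$ terms and the term $5\kappa\lambda$ together contribute at most $\eta\Lambda_i$ to $I_i$. It remains to account for the operation that precedes the pruning.

An insertion adds an edge of weight $Ma_v$, and
$$\ln^+\frac{Ma_v}{\theta}-\ln^+\frac{a_v}{M\theta}\le2\ln M.$$
A deletion relabels at most $M$ edges, which raises $\Phi_\theta$ by at most $M\ln M$. So for either kind of update,
$$I_i\le (M\ln M+\lambda+4+\eta)\Lambda_i\le(2M\ln M)\,\Lambda_i.\tag{5}$$

A swap in step $i$ has level $p=\operatorname{top}(T_{i-1})$. With $L=\Lambda_i$, it lowers $\sum_e g_L(w(e))$ by at least
$$g_L(p)-g_L\Big(\frac p{1+\varepsilon}\Big)\ge\frac{\varepsilon}{1+\varepsilon}\min\{p,L\}\ge\frac\varepsilon2\Lambda_{i-1}.$$
So for a swap,
$$I_i\le\eta\Lambda_i-\frac\varepsilon2\Lambda_{i-1}.\tag{6}$$

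*The contribution of one update and its swaps.* Let step $u$ be an update. If line 3 stops early, it reaches a tree with $\operatorname{top}=0$. Then $\Lambda_i=0$ for the update and all its swaps, and they contribute nothing. Otherwise steps $u+1,\dots,u+K$ are swaps. By (5), (6) and the monotonicity of $\Lambda$,
$$\sum_{i=u}^{u+K}I_i\le\eta(\Lambda_{u+K}-\Lambda_u)+\Big(2M\ln M-K\Big(\frac\varepsilon2-\eta\Big)\Big)\Lambda_u\le\eta(\Lambda_{u+K}-\Lambda_u).$$
The last inequality uses $\eta\le\varepsilon/4$ and the choice of $K$.

Summing over all updates gives $\sum_iI_i\le\eta\Lambda_z\le\eta\,w(T)$. Substituting into (4),
$$w(T)\le\frac{1+2\varepsilon}{1-2\eta}\,d(P)\le(1+3\varepsilon)\,\mathrm{HP}(S).\qquad ∎$$

We now remove the dead nodes from the output.

**Theorem 4.5.** *For every $0<\varepsilon\le1/5$, there is a deterministic algorithm that maintains, under arbitrary insertions and deletions, a spanning tree $\hat T$ of $S$ with*
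$$d(\hat T)\le(1+3\varepsilon)\,\mathrm{HP}(S)\le(2+6\varepsilon)\,\mathrm{St}(S).$$
*Every update changes $O(\varepsilon^{-4}\log^2(1/\varepsilon))$ edges, and $\hat T$ has maximum degree $O(\varepsilon^{-3}\log(1/\varepsilon))$. With the same recourse, one can maintain a tour of $S$ of length at most $(2+6\varepsilon)\,\mathrm{TSP}(S)$.*

*Proof.* Apply Observation 2 to the forest of soft edges on $V$, with the live nodes marked. Drop one edge from each cycle to obtain a path, and keep the previous choice in every cycle that has not changed. Let $\hat T$ consist of these paths and the firm edges.

Every tree of soft edges contains a live node, and firm edges touch only live nodes. Replacing each such tree by a path through its live nodes therefore yields a spanning tree of $S$. Its degree is at most $M+2$. Soft edges are paid for at most twice and $M\ge2$, so $d(\hat T)\le w(T)$. Theorem 4.4 gives the length bound.

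An update makes $O(M+K)$ elementary changes to the firm edges and the soft forest, and each alters $O(1)$ edges of $\hat T$. This gives the recourse bound.

For the tour, apply Observation 2 to all of $T$. The resulting cycle has length at most $2d(T)\le2w(T)\le(2+6\varepsilon)\,\mathrm{HP}(S)$. ∎

Replacing $\varepsilon$ by $\varepsilon/6$ gives the factors stated in the introduction.

### 4.4 Runtime analysis and a smaller budget for insertions

The second invariant implies $|V|\le2|S|$, so an insertion needs $O(|S|)$ distance queries. To find a swap of maximum level, it suffices to compute the heaviest edge on the tree path between every pair of nodes. This takes $O(|S|^2)$ time, so an update takes $O(K|S|^2)$ time.

Without deletions, labels are unnecessary and the budget can be much smaller. Assume the points are distinct, fix an integer $q\ge1$, and let $\beta=2^{1/q}$. Define the *rank* of an edge by $\operatorname{rk}(e)=\lceil\log_\beta d(e)\rceil$. Attach each new point to its nearest predecessor. Then do the following $q$ times: among the tree edges that can be replaced by an edge of lower rank, replace one of maximum rank, if any exists.

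**Theorem 4.6.** *This algorithm maintains a spanning tree $T$ with $d(T)\le2^{1/q}\,\mathrm{HP}(S)\le2^{1+1/q}\,\mathrm{St}(S)$.*

*Proof.* For an integer $j$, let $\phi_j(H)=\sum_{e\in H}\max\{0,\operatorname{rk}(e)-j\}$. Let $\Psi_j(S)$ be the minimum of $\phi_j$ over Hamiltonian paths on $S$. We show by induction that $\phi_j(T)\le\Psi_j(S)$ for all $j$ after each update.

Suppose $v$ is attached by the edge $f$, and take an optimal path for $\Psi_j(S\cup\{v\})$. Its edges at $v$ have rank at least $\operatorname{rk}(f)$. Skipping $v$ creates at most one edge, whose rank exceeds the larger rank at $v$ by at most $q$. Hence
$$\Psi_j(S\cup\{v\})\ge\Psi_j(S)+\phi_j(\{f\})-q.$$
So $\phi_j(T)-\Psi_j$ is at most $q$ immediately after the attachment.

Suppose this difference is positive. Then for some $i\ge j$, the tree has more edges of rank above $i$ than the path attaining $\Psi_j$ does. Some path edge of rank at most $i$ therefore joins two of the pieces left by deleting those tree edges. The next replacement then removes an edge of rank above $j$ and lowers $\phi_j(T)$ by at least 1. No replacement increases $\phi_j$, so $q$ replacements restore the inequality.

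Finally, $\sum_{j\in\mathbb Z}\beta^j\phi_j(H)$ is a fixed positive multiple of $\sum_{e\in H}\beta^{\operatorname{rk}(e)}$. For a shortest Hamiltonian path $P$ we conclude that
$$d(T)\le\sum_{e\in T}\beta^{\operatorname{rk}(e)}\le\sum_{e\in P}\beta^{\operatorname{rk}(e)}\le\beta\,d(P).\qquad ∎$$

## 5 Related Work

**Steiner trees with recourse.** Imase and Waxman [5] obtained a constant factor with $O(m^{3/2})$ total changes over $m$ updates. For insertions only, Megow et al. [7] maintained a $(1+\varepsilon)$-approximate minimum spanning tree and a $(2+\varepsilon)$-approximate tour with constant amortized recourse. Gu et al. [3] showed that one swap per insertion suffices for a constant factor.

The closest work is that of Gupta and Kumar [4], who obtained constant worst-case recourse for deletions only and constant amortized recourse for mixed updates. Łącki et al. [6] obtained the factor $2+\varepsilon$ for mixed updates, with amortized recourse that depends logarithmically on the aspect ratio. Both of these works allow deleted points in the output. Theorem 4.5 gives the factor $2+\varepsilon$ and constant recourse together, in the worst case, and without deleted points.

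**Techniques from earlier work.** Retaining a deleted node while its degree is at least 3 goes back to [5], as does the use of packing arguments to bound greedy attachment distances. Potentials based on products of edge lengths appear in the amortized analyses of [3, 4], and $\Phi_\theta$ is a truncated logarithm of such a product. Expressing tree weight through component counts at all thresholds is standard; see [2]. To our knowledge, the firm and soft labels, Lemmas 4.1 and 4.3, and the accounting in Theorems 4.4 and 4.6 are new.

**Metric forest completion.** Veldt et al. [8] introduced completion through representatives and proved a 2.62-approximation, which was later improved to 2 [9]. Their forest is part of the input, and each detour is charged to an entire component. Our forest changes with the working tree, and Lemma 4.1 charges detours separately at each scale. This is needed because each scale is examined at a different moment in the past.

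**Another online TSP.** The name *online metric TSP* is also used for irrevocably placing arriving points in the cells of an array [1]. That problem has neither deletions nor recourse, and our results do not address it.

## 6 Conclusions and Discussion

We have shown that a constant number of edge changes per update suffices to maintain a $(2+\varepsilon)$-approximate Steiner tree under arbitrary insertions and deletions. The factor 2 is optimal for algorithms that use only the points seen so far.

Several questions remain. Our constants are large and have not been optimized, and it would be interesting to know whether the $O(1/\varepsilon)$ budget of Theorem 4.6 extends to deletions. Our update time is quadratic, so a faster way to find high-level swaps would be needed at large scale. Finally, Theorem 3.1 does not apply to tours, or to algorithms that know the ambient metric and may use points that have not arrived. We leave open whether constant worst-case recourse permits a factor below 2 in either setting.
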